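\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ph}{\varphi}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Turaev--Viro theories detect pseudo-Anosov maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
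We show that a mapping class of a hyperbolic surface has a pseudo-Anosov
piece if and only if it acts with infinite order in some Turaev--Viro
theory. The wreath product of the $SO(3)$ category at a prime $p$ with the
symmetric group $S_n$ works for all large $p$ and $n$. The main step is
the generic case of the Andersen--Masbaum--Ueno conjecture at prime
levels: on a surface with boundary, a mapping class with a homological
eigenvalue outside the unit circle has infinite order in the $SO(3)$
theory at every large prime. On closed surfaces the same holds, generically,
outside a set of primes of small density.
\end{abstract}

\maketitle

\section*{Introduction}

The state sum of Turaev and Viro \cite{TV}, in the form given by Barrett
and Westbury \cite{BW}, turns a spherical fusion category $\C$ into a
3-dimensional TQFT $Z_\C$. Balsam and Kirillov \cite{BK} extended it to
surfaces with boundary, and it was identified with the Reshetikhin--Turaev
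theory of the center $Z(\C)$ in \cite{B,TVi}. Each $\C$ thus gives
representations of all mapping class groups, whose characters compute the
invariants of mapping tori:
$$
Z_\C(M_\ph)=\tr Z_\C(\ph).
$$
One would like to know how much of the dynamics of $\ph$, or of the
geometry of $M_\ph$, these representations retain.

Dehn twists have finite order in all of them. Andersen, Masbaum and Ueno
\cite{AMU} conjectured that a pseudo-Anosov map has infinite order in the
$SU(2)$ and $SO(3)$ theories at every sufficiently large level. This is
known as the AMU conjecture. It has been proved for the four-holed sphere
\cite{AMU} and the one-holed torus \cite{S1}, for some braids \cite{EJ,S2},
and for some point-pushing maps \cite{MS}. Detcherry and Kalfagianni
\cite{DK} showed that it follows from the Chen--Yang volume conjecture, and
obtained further families of examples in this way. Detcherry \cite{D}
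proved it at prime levels for the commutator subgroup of the Johnson
kernel. At a fixed prime level the image of the whole group is known to be
large (see \cite{DGS}), but this says nothing about a given element. As far
as we know, the conjecture was open for generic mapping classes in every
genus $g\ge2$. We are also not aware of an earlier proof that each
pseudo-Anosov map has infinite order in even one Turaev--Viro theory.

In this paper we prove the last statement, in the following form. Let
$\C_p$ be the $SO(3)$ category at the prime $p$. If $\ph$ has a
pseudo-Anosov piece, then it has infinite order in the theory of the
wreath product
$$
\C_p\wr S_n
$$
for all large $n$ and all large $p$. It follows that a closed 3-manifold
fibered with fiber of genus at least 2 has positive simplicial volume
exactly when some Turaev--Viro invariant is unbounded on its cyclic covers.

We deduce this from results on the AMU conjecture itself. For surfaces with
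boundary we prove the conjecture at all large prime levels, for every $\ph$
having an eigenvalue outside the unit circle on homology. This class
contains the generic mapping class. For a generic mapping class of a closed
surface of genus $g$, we prove it outside a set of primes of density at
most $1/(2^{g-1}g!)$. Precise statements are in Section~\ref{s:results}.
We do not prove the whole conjecture. Composite levels are not treated, and
a class that acts trivially on homology is detected only after passing to
the wreath product.

The argument is arithmetic. If a matrix over $\Z[e^{2\pi i/p}]$ has finite
order, then the Brauer character of its reduction modulo $p$ is a rational
number. We compute this character in terms of the action of $\ph$ on
homology, and show that it is irrational. The reduction of the $SO(3)$
representations modulo $p$ is due to Gilmer and Masbaum
\cite{GM1,GM2,GM3}, who also found its formal character \cite{GM4}. The
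idea of using their integral lattices for the AMU conjecture appears in
\cite{D}, where the opposite extreme, of classes deep in the Johnson
filtration, is considered. To reach all pseudo-Anosov maps we pass to
finite covers and use the theorems of Liu \cite{Liu} and Agol \cite{Ag}.

\section{Preliminaries I: Turaev--Viro theories}\label{s:tv}

All categories are over $\CC$. As in \cite{BK}, an \emph{extended surface}
$N$ is a closed oriented surface with finitely many, possibly zero,
framed embedded disks. We take $N$ connected and write $N^\circ$ for the
complement of the disks. The mapping class group $\Mod(N)$ is taken
relative to the disks. By the Nielsen--Thurston classification, if
$\chi(N^\circ)<0$, then every $\ph\in\Mod(N)$ either has a pseudo-Anosov
piece or has a power which is a product of powers of disjoint Dehn twists.

Let $\C$ be a spherical fusion category, and let $Y$ be a coloring of the
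disks by simple objects of $Z(\C)$. Then $\Mod(N)$ acts on the space
$Z_\C(N,Y)$ of \cite{BK}, and we denote the action of $\ph$ by $Z_\C(\ph)$.
We use the following facts from \cite{BK,B,TVi}.

\begin{enumerate}
\item[(T1)] If $N$ has no disks and $M_\ph$ is the mapping torus, then
$Z_\C(M_\ph)=\tr Z_\C(\ph)$.
\item[(T2)] If $N$ has disks and $N'$ is the double of $N^\circ$, then the
gluing axiom gives
$$
Z_\C(N')\simeq\bigoplus_Y Z_\C(N,Y)\otimes Z_\C(N,Y)^*.
$$
The double of $\ph$ acts on each summand as $Z_\C(\ph)$ tensored with its
contragredient.
\item[(T3)] Dehn twists have finite order. Indeed, they are diagonalizable,
and their eigenvalues are twists of simple objects of $Z(\C)$, which are
roots of unity by Vafa's theorem \cite[Theorem 3.1.19]{BaK}.
\end{enumerate}

Applying a field automorphism $\gamma$ of $\CC$ to the structure constants
of $\C$ gives the Galois conjugate category $\C^\gamma$. Clearly
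$Z_{\C^\gamma}(M)=\gamma(Z_\C(M))$ for closed $M$.

The \emph{wreath product} $\C\wr S_n$ is the crossed product of
$\C^{\boxtimes n}$ with the permutation action of $S_n$. Its simple objects
are the pairs $(X,s)$, where $X=X_1\boxtimes\dots\boxtimes X_n$ is simple
and $s\in S_n$. The tensor product is
$$
(X,s)\otimes(X',s')=(X\otimes s(X'),ss'),\qquad s(X')_i=X'_{s^{-1}(i)}.
$$
This category is spherical, with $\dim(X,s)=\dim X$. It is unitary if $\C$
is.

\section{Preliminaries II: the $SO(3)$ theory modulo $p$}\label{s:so3}

Let $p\ge5$ be a prime, and put
$$
d=\frac{p-1}{2},\qquad \zeta=e^{2\pi i/p},\qquad
y_j=\zeta^j+\zeta^{-j}\quad(1\le j\le d).
$$
Let $\C_p$ be the category of integer spin representations of quantum
$\mathfrak{sl}_2$ at level $p-2$. It is unitary and modular. Its simple
objects are indexed by the spins $c=0,\dots,d-1$, and their twists are
$\zeta^{c(c+1)}$. Its Reshetikhin--Turaev theory is the $SO(3)$ theory of
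\cite{BHMV}.

Define monic polynomials $v_c$ of degree $c$ by
$$
v_c(z+z^{-1})=z^c+z^{c-1}+\dots+z^{-c},
$$
and put $P=v_d$, so that $P(x)=\prod_j(x-y_j)$. By the Verlinde formula,
the space assigned to the sphere with disks of spins $c_0,\dots,c_g$ has
dimension
\begin{equation}\label{e:verlinde}
n(c_0,\dots,c_g)=\frac1p\sum_{j=1}^d(2-y_j)\prod_{i=0}^g v_{c_i}(y_j).
\end{equation}

Let $N$ have genus $g\ge1$. Give one of its disks the spin $c$ and all
others the spin $0$, and denote the resulting projective representation of
$\Mod(N)$ by $\rho_{p,c}$. Disks of spin $0$ can be forgotten, so
$\rho_{p,0}$ is also defined when $N$ has no disks.

\begin{theorem}[Gilmer--Masbaum \cite{GM1,GM2,GM3}]\label{t:GM}
\leavevmode
\begin{enumerate}
\item In a suitable basis, every $\rho_{p,c}(\ph)$ is an invertible matrix
over $\Z[\zeta]$, well defined up to a power of $\zeta$. Up to this factor,
a Dehn twist is diagonalizable, with eigenvalues among the $d$ twists of
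$\C_p$.
\item The reduction of $\rho_{p,c}$ modulo $1-\zeta$ is a linear
representation over $\F_p$. On each of its composition factors, $\Mod(N)$
acts through its action on $H_1(N;\F_p)$, that is, through
$\Sp_{2g}(\F_p)$.
\item For $g=1$, this reduction is the module $\Sym^{d-1-c}$ of
$\SL_2(\F_p)$.
\end{enumerate}
\end{theorem}

Since Dehn twists generate $\Mod(N)$, the determinant of $\rho_{p,c}(\ph)$
is a root of unity.

By the Turaev--Walker theorem \cite{T}, $Z_{\C_p}(M)$ is the squared
modulus of the $SO(3)$ invariant of $M$. The latter lies in a cyclotomic
field, where complex conjugation commutes with all automorphisms. Hence,
for every automorphism $\gamma$ of $\CC$, every closed $M$ and every
mapping class $\ph$ of a surface without disks,
\begin{equation}\label{e:positive}
\gamma(Z_{\C_p}(M))\ge0,\qquad
\gamma(Z_{\C_p}(M_\ph))=|\tr\gamma(\rho_{p,0}(\ph))|^2.
\end{equation}

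We call a matrix \emph{quasi-unipotent} if all its eigenvalues are roots of
unity. Suppose that $\rho_{p,c}(\ph)$ is not quasi-unipotent. Then no
positive power of it is a scalar, because its determinant is a root of
unity. Moreover, its eigenvalues are nonzero algebraic integers, so by
Kronecker's theorem some conjugate $\gamma(\rho_{p,c}(\ph))$ has spectral
radius greater than~$1$.

\section{Mapping classes of infinite order}\label{s:results}

Let $\Delta_\ph(t)$ be the characteristic polynomial of $\ph$ on
$H_1(N;\Z)$, and write its roots as
$\lambda_1^{\pm1},\dots,\lambda_g^{\pm1}$. We call $\ph$ \emph{expanding}
if one of them lies outside the unit circle. Equivalently, $\Delta_\ph$ is
not a product of cyclotomic polynomials.

\begin{theorem}\label{t:boundary}
Let $N$ have genus $g\ge1$ and at least one disk, and let $p>2g+1$. If
$\rho_{p,c}(\ph)$ is quasi-unipotent for every $c$, then $\Delta_\ph$ is
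congruent modulo $p$ to a product of cyclotomic polynomials.

In particular, let $\ph$ be expanding, and let $H$ bound the absolute
values of the coefficients of $\Delta_\ph$. Then for every prime
$p>\max\bigl(2g+1,\,H+\binom{2g}{g}\bigr)$ there is a spin $c$ for which
$\rho_{p,c}(\ph)$ has infinite order.
\end{theorem}

\begin{theorem}\label{t:closed}
Let $N$ have genus $g\ge2$ and no disks, and let $\ph$ be expanding. Then
$\rho_{p,0}(\ph)$ is not quasi-unipotent, and so has infinite order, for
the following primes.
\begin{enumerate}
\item If some $\lambda_i$ is a root of unity: all large $p$.
\item If $\lambda_1,\dots,\lambda_g$ are multiplicatively independent: all
large $p$ for which neither $\ph^{p-1}$ nor $\ph^{p+1}$ acts trivially on
$H_1(N;\F_p)$.
\item If the $\lambda_i$ generate a group of rank at least $2$: a set of
primes of positive lower density.
\end{enumerate}
\end{theorem}

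These theorems will be proved in Sections~\ref{s:boundary} and
\ref{s:closed}.

\begin{corollary}\label{c:generic}
Let $g\ge2$, and suppose that the Galois group of $\Delta_\ph$ is the full
group of signed permutations of $\lambda_1,\dots,\lambda_g$. If $N$ has a
disk, then the AMU conjecture holds for $\ph$ at all large primes. If $N$
has no disks, then it holds outside a set of primes of density at most
$1/(2^{g-1}g!)$.
\end{corollary}
\begin{proof}
The Galois group is not abelian, so the $\lambda_i$ are not all roots of
unity and $\ph$ is expanding. The multiplicative relations among the
$\lambda_i$ span a proper subrepresentation of the irreducible
representation $\Q^g$ of this group, so there are none. The large primes
excluded in Theorem~\ref{t:closed}(2) are those whose Frobenius element
fixes every $\lambda_i$ or inverts every $\lambda_i$. By Chebotarev's
theorem they have density $2/(2^gg!)$.
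\end{proof}

The hypothesis of the corollary holds with probability tending to $1$ for
the random walk on $\Mod(N)$ defined by a finite symmetric generating set;
see \cite[Chapter 7]{Ko}.

The main result of the paper needs no homological hypothesis.

\begin{theorem}\label{t:main}
Let $\chi(N^\circ)<0$ and $\ph\in\Mod(N)$.
\begin{enumerate}
\item If $\ph$ has no pseudo-Anosov piece, then it has finite order on
$Z_\C(N,Y)$ for every spherical fusion category $\C$ and every coloring
$Y$.
\item If $\ph$ has a pseudo-Anosov piece, then there are $n_0,p_0$ with the
following property. For all $n\ge n_0$ and all primes $p\ge p_0$, the class
$\ph$ has infinite order on $Z_{\C_p\wr S_n}(N,Y)$ for some coloring $Y$.
\item In \textup{(2)}, suppose that $N$ has no disks. Then some Galois
conjugate $\C'$ of $\C_p\wr S_n$ satisfies
$$
\limsup_{k\to\infty}|Z_{\C'}(M_{\ph^k})|^{1/k}>1.
$$
\end{enumerate}
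\end{theorem}

The proof is in Section~\ref{s:covers}. By Thurston's hyperbolization
theorem and additivity of simplicial volume under gluing along
incompressible tori, $M_\ph$ has positive simplicial volume exactly when
$\ph$ has a pseudo-Anosov piece. So we obtain the following.

\begin{corollary}
Let $N$ have genus at least $2$ and no disks. Then $M_\ph$ has positive
simplicial volume if and only if the sequence $Z_\C(M_{\ph^k})$ is unbounded
for some spherical fusion category $\C$. If the simplicial volume is zero,
the sequence is periodic for every $\C$.
\end{corollary}

\section{Brauer traces}\label{s:brauer}

Choose a prime ideal $\pp$ above $p$ in the ring of all algebraic integers.
Let $\mu'$ be the group of complex roots of unity of order prime to $p$.
Reduction modulo $\pp$ is an isomorphism $\mu'\to\ov{\F}_p^\times$, and we
call its inverse \emph{lifting}. Recall that
\begin{equation}\label{e:disjoint}
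\Q(\mu')\cap\Q(\zeta)=\Q.
\end{equation}
The \emph{Brauer trace} of an invertible matrix over $\ov\F_p$ is the sum of
the lifts of its eigenvalues. We write $\beta_c(\ph)$ for the Brauer trace
of the reduction of $\rho_{p,c}(\ph)$. It depends only on the composition
factors of the reduction.

\begin{lemma}\label{l:rational}
If $\rho_{p,c}(\ph)$ is quasi-unipotent, then $\beta_c(\ph^k)\in\Q$ for all
$k$.
\end{lemma}
\begin{proof}
Write the eigenvalues of $U=\rho_{p,c}(\ph)^k$ as $\omega_i\eta_i$, where
$\omega_i\in\mu'$ and $\eta_i$ has order a power of $p$. Since
$\eta_i\equiv1$ modulo $\pp$, we have $\beta_c(\ph^k)=\sum\omega_i$. Choose
a power $q$ of $p$ such that $\eta_i^q=1$ and $\omega_i^q=\omega_i$ for all
$i$. Then $\sum\omega_i=\tr U^q\in\Q(\zeta)$, and \eqref{e:disjoint}
applies.
\end{proof}

We now compute $\beta_c$.

\begin{theorem}\label{t:character}
Let $a_1^{\pm1},\dots,a_g^{\pm1}$ be the lifts of the eigenvalues of $\ph$
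on $H_1(N;\ov\F_p)$. Put $x_i=a_i+a_i^{-1}$ and $Q(y)=\prod_i(x_i-y)$.
Then
\begin{equation}\label{e:character}
\beta_c(\ph)=\frac{1}{p}\prod_{i=1}^gP(x_i)\;
\sum_{j=1}^d\frac{(2-y_j)\,v_c(y_j)}{Q(y_j)}.
\end{equation}
\end{theorem}

Note that $x_i\ne y_j$, because $a_i\in\mu'$. Thus $Q(y_j)\neq0$ and
$P(x_i)\ne0$. The formal character used in the proof is that of \cite{GM4};
we include a short derivation of it.

By the theorems of Steinberg and Curtis (see \cite[Chapter 2]{Hu}), every
simple $\ov\F_p$-representation of $\Sp_{2g}(\F_p)$ is the restriction of a
simple module $L$ of the algebraic group $\Sp_{2g}$, with restricted highest
weight, and $L$ remains simple over the Lie algebra. We write weights as
$(k_1,\dots,k_g)\in\Z^g$.

\begin{lemma}\label{l:weights}
If $L$ is a composition factor of the reduction of $\rho_{p,c}$, then all
its weights satisfy $|k_i|\le d-1$.
\end{lemma}
\begin{proof}
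For $g=1$ this follows from Theorem~\ref{t:GM}(3), so let $g\ge2$. Let
$x(t)=\sum_m t^me^{(m)}$ be the action on $L$ of the root subgroup of the
long root $(2,0,\dots,0)$. A nonseparating Dehn twist acts on homology by a
conjugate of $x(\pm1)$. So Theorem~\ref{t:GM}(1) gives $(x(1)-1)^d=0$.

It follows that the function $t\mapsto x(t)$ on $\F_p$ is a polynomial of
degree less than $d$. Reducing $\sum t^me^{(m)}$ modulo $t^p-t$ and taking
the coefficient of $t^d$, we get
$$
e^{(d)}+e^{(d+p-1)}+e^{(d+2(p-1))}+\dots=0.
$$
The terms shift weights by different amounts, so $e^{(d)}=0$. Hence the
root vector $e=e^{(1)}$ satisfies $e^d=0$.

Consider $L$ as a restricted module over the Lie algebra $\mathfrak{sl}_2$
of this root. Its composition factors are of the form $\Sym^m$ with $m<p$,
and $e^m\ne0$ on $\Sym^m$. So only $m\le d-1$ occur. Therefore every weight
of $L$ has $k_1$ congruent modulo $p$ to one of $-(d-1),\dots,d-1$. In
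particular no weight has $k_1=d$.

Let $l$ be the first coordinate of the highest weight. Then $|k_i|\le l$ for
all weights, and $k_1=-l$ occurs. The module $L$ is spanned by the vectors
obtained from a highest weight vector by applying negative simple root
vectors. As $g\ge 2$, each of these lowers $k_1$ by $0$ or $1$. So $k_1$
takes every value between $-l$ and $l$, and hence $l<d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:character}]
By Theorem~\ref{t:GM}(2), the semisimplification of the reduction of
$\rho_{p,c}$ extends to a module $W$ over the algebraic group $\Sp_{2g}$
whose summands are as in Lemma~\ref{l:weights}. The number $\beta_c(\ph)$ is
the formal character of $W$ evaluated at $(a_1,\dots,a_g)$.

Cut $N$ into $g$ one-holed tori and a planar surface. The mapping class
groups of the tori generate a subgroup whose image in $\Sp_{2g}(\F_p)$ is
$\SL_2(\F_p)^g$. By the gluing axiom, the restriction of $\rho_{p,c}$ to
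this subgroup is a sum of tensor products of the genus one representations
$\rho_{p,c_1},\dots,\rho_{p,c_g}$, with multiplicities $n(c,c_1,\dots,c_g)$.
The composition factors of a reduction do not depend on the choice of
lattice. So, by Theorem~\ref{t:GM}(3), the composition factors of $W$ over
$\SL_2(\F_p)^g$ are the modules
\begin{equation}\label{e:factors}
\Sym^{d-1-c_1}\otimes\dots\otimes\Sym^{d-1-c_g},
\end{equation}
with the same multiplicities.

By Lemma~\ref{l:weights}, the composition factors of $W$ over the algebraic
group $\SL_2^g$ are tensor products of modules $\Sym^m$ with $m<d$. These
remain simple and pairwise nonisomorphic over $\SL_2(\F_p)^g$. They are
therefore also given by \eqref{e:factors}, with the same multiplicities.
Writing $u_b(a)=(a^{d-b}-a^{b-d})/(a-a^{-1})$ for the character of
$\Sym^{d-1-b}$, and using \eqref{e:verlinde}, we obtain
$$
\beta_c(\ph)=\frac1p\sum_{j=1}^d(2-y_j)\,v_c(y_j)
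\prod_{i=1}^g\Bigl(\sum_{b=0}^{d-1}u_b(a_i)\,v_b(y_j)\Bigr).
$$

It remains to sum over $b$. Put $x=a+a^{-1}$ and $y=y_j$. Then
$$
u_{b-1}+u_{b+1}=xu_b,\qquad v_{b-1}+v_{b+1}=yv_b,
$$
with $v_{-1}=-1$, $v_0=1$ and $u_d=v_d(y)=0$. Hence $(x-y)u_bv_b$ is the
difference of the values of $u_{b-1}v_b-u_bv_{b-1}$ at $b$ and at $b+1$.
The sum telescopes:
$$
(x-y)\sum_{b=0}^{d-1}u_bv_b=u_{-1}+u_0=a^d+a^{d-1}+\dots+a^{-d}=P(x).
$$
This gives \eqref{e:character}.
\end{proof}

For $\ph=1$, formula \eqref{e:character} with $c=0$ reduces to the Verlinde
formula for the dimension in genus $g$, namely $\sum_j(p/(2-y_j))^{g-1}$.

\section{Surfaces with boundary}\label{s:boundary}

\begin{proof}[Proof of Theorem~\ref{t:boundary}]
Suppose that all $\rho_{p,c}(\ph)$ are quasi-unipotent. By
Lemma~\ref{l:rational}, the $d$ numbers $\beta_c(\ph)$ are rational. Put
$\kappa=\prod_iP(x_i)\ne0$, and regard \eqref{e:character} as a system of
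$d$ linear equations in the $d$ unknowns $\kappa/Q(y_j)$. Its coefficients
lie in $\Q(\zeta)$. Its matrix is invertible, because $v_c$ is monic of
degree $c$ and the $y_j$ are distinct and different from $2$. Hence
$$
Q(y_j)/\kappa\in\Q(\zeta),\qquad j=1,\dots,d.
$$

The polynomial $Q/\kappa$ has degree $g$, and $d\ge g+1$. By interpolation,
its coefficients lie in $\Q(\zeta)$. Its leading coefficient is
$\pm1/\kappa$, so $Q$ also has coefficients in $\Q(\zeta)$. But the
coefficients of $Q$ are algebraic integers in $\Q(\mu')$. By
\eqref{e:disjoint} they are rational integers. Thus
$$
\prod_{i=1}^g(t-a_i)(t-a_i^{-1})=(-t)^g\,Q(t+t^{-1})
$$
belongs to $\Z[t]$. Its roots are roots of unity, so it is a product of
cyclotomic polynomials. By the definition of the $a_i$, it is congruent to
$\Delta_\ph$ modulo $p$. This proves the first statement.

The coefficients of this polynomial are at most $\binom{2g}{g}$ in absolute
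value. If $p>H+\binom{2g}{g}$, the congruence is therefore an equality, and
$\ph$ is not expanding.
\end{proof}

\section{Closed surfaces}\label{s:closed}

For a closed surface only the spin $c=0$ is available, so we have to show
that one particular number is irrational. Let $g\ge2$. For
$a_1,\dots,a_g\in\mu'$, denote by $B_p(a_1,\dots,a_g)$ the right-hand side
of \eqref{e:character} with $c=0$.

Let $X$ be a free abelian group of finite rank, written multiplicatively.
Let $b_1,\dots,b_g\in X$, and let $\sigma$ be an automorphism of $X$ which
permutes the list $b_1^{\pm1},\dots,b_g^{\pm1}$.

\begin{lemma}\label{l:irrational}
Assume that one of the following holds.
\begin{enumerate}
\item[(I)] Some, but not all, of the $b_i$ are equal to $1$.
\item[(II)] The $b_i$ form a basis of $X$, and $\sigma$ is neither the
identity nor the inversion.
\end{enumerate}
Then there are a finite set $\Xi\subset X\setminus\{1\}$ and a number $p_1$
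with the following property. Let $p>p_1$ be a prime, and let
$a\colon X\to\mu'$ be a homomorphism such that $a(\sigma\xi)=a(\xi)^p$ for
all $\xi\in X$ and $a(\xi)\ne1$ for all $\xi\in\Xi$. Then
$B_p(a(b_1),\dots,a(b_g))$ is irrational.
\end{lemma}

The proof is a residue computation, which we postpone to
Section~\ref{s:computations}.

\begin{proof}[Proof of Theorem~\ref{t:closed}]
By Lemma~\ref{l:rational}, it suffices to find for each prime in question a
power of $\ph$ with irrational $\beta_0$. Let $\Lambda$ be the
multiplicative group generated by the $\lambda_i$, and let $K$ be the field
they generate. In (2) the group $\Lambda$ is torsion-free. In (1) and (3) we
arrange this by replacing $\ph$ with a power.

(1) and (2). Let $p$ be unramified in $K$, and let $\sigma$ be the Frobenius
element at $\pp$. Take $X=\Lambda$ and $b_i=\lambda_i$, and let $a(\xi)$ be
the lift of $\xi$ modulo $\pp$. Then $a(\sigma\xi)=a(\xi)^p$, and
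$\beta_0(\ph)=B_p(a(b_1),\dots,a(b_g))$ by Theorem~\ref{t:character}.

In case (1), condition (I) holds. In case (2), let $p$ be so large that
$\Delta_\ph$ has distinct roots modulo $p$. If $\sigma$ were the identity or
the inversion, then $\ph^{p-1}$ or $\ph^{p+1}$ would act trivially on
$H_1(N;\F_p)$. So condition (II) holds.

There are only finitely many possibilities for $\sigma$, and hence finitely
many sets $\Xi$ to consider. For $\xi\in\Xi$, the nonzero algebraic integer
$\xi-1$ lies in $\pp$ for only finitely many $p$. So
Lemma~\ref{l:irrational} applies for all large $p$.

(3) Since $\Lambda$ has rank at least $2$, there is a surjective
homomorphism $w$ from $\Lambda$ to an infinite cyclic group
$X=\langle\xi_0\rangle$ with $w(\lambda_1)=1$. Put $b_i=w(\lambda_i)$ and
$\sigma=\mathrm{id}$. Condition (I) holds. Choose a prime $\ell$ so large
that $\Xi$ contains no $\ell$-th power and that
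$$
\Lambda/\Lambda^\ell\to K^\times/(K^\times)^\ell
$$
is injective. The latter is possible because $\Lambda$ has finite index in
the group of elements of $K^\times$ having a power in $\Lambda$. Let
$a\colon X\to\CC^\times$ send $\xi_0$ to a primitive $\ell$-th root of unity
$\zeta_\ell$.

The degree of $K(\zeta_\ell)$ over $K$ is prime to $\ell$, so the displayed
map stays injective when $K$ is replaced by $K(\zeta_\ell)$. By Kummer
theory, the Galois group of $K(\zeta_\ell,\Lambda^{1/\ell})$ over
$K(\zeta_\ell)$ is then $\Hom(\Lambda,\langle\zeta_\ell\rangle)$. By
Chebotarev's theorem, a positive proportion of the primes $p$ split
completely in $K(\zeta_\ell)$ and admit a choice of $\pp$ such that
$$
\lambda^{(p-1)/\ell}\equiv a(w(\lambda))\pmod\pp
\qquad\text{for all }\lambda\in\Lambda.
$$
For these primes $a^p=a$, and
$\beta_0(\ph^{(p-1)/\ell})=B_p(a(b_1),\dots,a(b_g))$. By
Lemma~\ref{l:irrational}, this number is irrational once $p>p_1$.
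\end{proof}

\section{Wreath products and finite covers}\label{s:covers}

The following formula is the state sum version of the description of
permutation orbifolds by coverings; compare \cite{Ban,BS}.

\begin{lemma}\label{l:covers}
Let $M$ be a closed connected oriented $3$-manifold. For a homomorphism
$f\colon\pi_1(M)\to S_n$, let $M_f$ be the associated $n$-fold cover, which
may be disconnected. Then
$$
Z_{\C\wr S_n}(M)=\frac1{n!}\sum_{f}Z_\C(M_f).
$$
\end{lemma}
\begin{proof}
We use the state sum of \cite[Section 4]{BK} for a triangulation of $M$ with
$v$ vertices, which we order. A simple labeling assigns a pair
$(X_{xy},s_{xy})$ to each edge with vertices $x<y$. The state space of a
triangle $x<y<z$ is zero unless $s_{xz}=s_{xy}s_{yz}$. So only labelings for
which $s$ is a flat connection contribute.

Fix such an $s$. It defines a triangulated $n$-fold cover of $M$, with
vertices $(x,i)$ and with an edge from $(x,i)$ to $(y,s_{xy}^{-1}(i))$ for
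each edge $xy$. Label this edge by the $i$-th factor of $X_{xy}$. This is a
bijection between the choices of the $X_{xy}$ and the simple labelings of
the cover by $\C$. The $i$-th factor of $X_{xy}\otimes s_{xy}(X_{yz})$ is
the product of the labels along the lift of the path $xyz$ starting at
$(x,i)$. Hence the state space of each triangle is the tensor product of the
state spaces of its $n$ lifts.

The action of $S_n$ only permutes factors, so associativity, duality and
traces in $\C\wr S_n$ are computed factor by factor. Thus the vector
assigned to a tetrahedron is the tensor product of the vectors assigned to
its lifts, and the dimension of an edge label is the product of the
dimensions of the lifted labels. If $\DD^2$ is the global dimension of $\C$,
then each vertex of $M$ has weight $(n!\,\DD^{2n})^{-1}$.

So the labelings with the given $s$ contribute $(n!)^{-v}$ times the
invariant $Z_\C$ of the cover. Finally, each $f$ is the holonomy of exactly
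$(n!)^{v-1}$ flat connections.
\end{proof}

We use two results from topology. Liu \cite{Liu} proved that a mapping class
of a closed surface with a pseudo-Anosov piece has an expanding lift to some
finite cover; see \cite{Ha} for surfaces with boundary. Agol \cite{Ag}
proved that every closed hyperbolic 3-manifold has finite covers with
arbitrarily large first Betti number.

\begin{lemma}\label{l:lift}
Let $N$ have genus at least $2$ and no disks, and let $\ph$ have a
pseudo-Anosov piece. Then some power $\ph^m$, $m\ge1$, has a lift $\psi$ to
a connected finite cover of $N$ such that $\psi$ is expanding and has the
eigenvalue $1$ on homology.
\end{lemma}
\begin{proof}
Every connected finite cover of $M_\ph$ is the mapping torus of a lift of a
power of $\ph$ to a connected finite cover of $N$. By Liu's theorem, one of
these lifts is expanding.

We claim that one of them has the eigenvalue $1$. If $\ph$ is pseudo-Anosov,
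then $M_\ph$ is hyperbolic. By Agol's theorem it has a finite cover with
$b_1\ge2$, and the monodromy of that cover has the eigenvalue $1$. Otherwise
a power of $\ph$ preserves an essential simple closed curve. This curve has
a nonseparating lift to some cover of degree at most $2$, and a lift of a
further power of $\ph$ fixes the homology class of the lifted curve.

Take a common finite cover of the two mapping tori, and let $\psi$ be its
monodromy. The rational homology of its fiber maps onto that of both
previous fibers. These maps intertwine $\psi$ with positive powers of the
two monodromies, so $\psi$ has both properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Part (1) follows from (T3) and the Nielsen--Thurston classification.

Suppose now that $\ph$ has a pseudo-Anosov piece and that $N$ has no disks.
Take $m$ and $\psi$ from Lemma~\ref{l:lift}, and let $n_0$ be the degree of
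the cover of $N$. By Theorem~\ref{t:closed}(1), there is $p_0$ such that
$\rho_{p,0}(\psi)$ is not quasi-unipotent for $p\ge p_0$. Fix such a prime
$p$ and an integer $n\ge n_0$. Choose $\gamma$ so that the matrix
$U=\gamma(\rho_{p,0}(\psi))$ has spectral radius $r>1$. Put
$U'=\gamma(\rho_{p,0}(\ph^m))$. Its determinant is a root of unity, so its
spectral radius is at least $1$.

Let $\C'=(\C_p\wr S_n)^\gamma$. Apply $\gamma$ to the formula of
Lemma~\ref{l:covers} for $M=M_{\ph^{mk}}$. By \eqref{e:positive}, every term
is nonnegative. One of the covers is the disjoint union of $M_{\psi^k}$ and
$n-n_0$ copies of $M$. Keeping only that term, we get
$$
Z_{\C'}(M_{\ph^{mk}})\ge\frac1{n!}\,|\tr U^k|^2\,|\tr U'^k|^{2(n-n_0)}.
$$
By Dirichlet's approximation theorem, there are infinitely many $k$ for
which all eigenvalues of $U^k$ and $U'^k$ have argument in
$(-\pi/3,\pi/3)$. For these $k$ we have $|\tr U^k|\ge r^k/2$ and
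$|\tr U'^k|\ge1/2$. This proves (3).

In particular, the numbers $Z_{\C_p\wr S_n}(M_{\ph^k})$, which are the
images of the $Z_{\C'}(M_{\ph^k})$ under $\gamma^{-1}$, take infinitely many
values. By (T1), $\ph$ has infinite order on $Z_{\C_p\wr S_n}(N)$. This
proves (2) when $N$ has no disks.

If $N$ has disks, then the double of $N^\circ$ has genus at least $2$, and
the double of $\ph$ has a pseudo-Anosov piece. So the double has infinite
order for all large $n$ and $p$. There are finitely many colorings $Y$, and
by (T2), $\ph$ has infinite order for at least one of them.
\end{proof}

\section{Some computations}\label{s:computations}

\subsection{Proof of Lemma~\ref{l:irrational}}
Let $e$ be the number of indices with $b_i=1$, and let $E$ be the set of
distinct nontrivial elements among the $b_i^{\pm1}$. Let $\Xi_0$ consist of
the nontrivial elements among the products $b_ib_k^{\pm1}$, including those
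with $i=k$. We will take $\Xi\supset\Xi_0$. Put $a_i=a(b_i)$. Then $a$ is
injective on $E$ and does not take the values $\pm1$ there.

\subsubsection*{Step 1: a residue formula.}
We have $P(2)=p$. For $a_i\ne1$ we have
$$
P(x_i)^2=\frac{2-a_i^p-a_i^{-p}}{2-a_i-a_i^{-1}}.
$$
Raising to the power $p$ permutes the list of the $a_i^{\pm1}$. Therefore
$\prod_iP(x_i)=\pm p^e$, and
$$
B_p(a_1,\dots,a_g)=\pm p^{e-1}S,\qquad\text{where}\quad
S=\sum_{j=1}^d\Phi(y_j),\quad\Phi(y)=\frac{2-y}{Q(y)}.
$$
We have to show that $S\notin\Q$.

Put $\tau(z)=(z+1)/(z-1)$, and consider the form
$$
\Phi(z+z^{-1})\,\frac p2\,\tau(z^p)\,\frac{dz}{z}.
$$
It is regular at $0$ and $\infty$, since $g\ge2$. Its residue at
$\zeta^{\pm j}$ is $\Phi(y_j)$. All its other poles lie in
$a(E\cup\{1\})$. Near $a(b)$ we substitute $z=a(b)\exp u$, so that
$z^p=a(\sigma b)\exp(pu)$. The residue theorem gives
\begin{equation}\label{e:residue}
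-2S=a(R(p)),
\end{equation}
where
$$
R(s)=\sum_{b\in E\cup\{1\}}\Res_{u=0}\,
\Phi\bigl(b\exp u+b^{-1}\exp(-u)\bigr)\,\frac s2\,
\tau\bigl(\sigma(b)\exp(su)\bigr)\,du.
$$
In this formula $s$ is a variable, and $x_i$ stands for the element
$b_i+b_i^{-1}$ of the group ring $\Q[X]$. Expanding in $u$, we see that $R$
is a polynomial in $s$. Its coefficients lie in the ring obtained from
$\Q[X]$ by inverting the elements $1-\xi$ with $\xi\in\Xi_0$, and $a$
extends to this ring. The polynomial $R$ depends only on $X$, the $b_i$ and
$\sigma$.

\subsubsection*{Step 2: some coefficient of $R$ is not in $\Q$.}
Assume (I). The terms with $b\ne1$ are divisible by $s$, and
$\frac s2\tau(\exp(su))\equiv1/u$ modulo $s$. So $R(0)$ is the constant term
of the Laurent series $\Phi(2\cosh u)$.

Choose a homomorphism $w\colon X\to\Z$ such that $w_i=w(b_i)\ne0$ whenever
$b_i\ne1$. Specialize $\xi\mapsto\exp(\varepsilon w(\xi))$, and put
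$u=\varepsilon v$. As $\varepsilon\to0$, we have
$$
\varepsilon^{2g-2}\,\Phi(2\cosh\varepsilon v)\longrightarrow
(-v^2)^{1-e}\prod_{b_i\ne1}\frac1{w_i^2-v^2},
$$
uniformly on the circle $|v|=1/2$. The product on the right is nonempty, so
every even power of $v$ occurs in its Taylor series with a positive
coefficient. Since $e\ge1$, the limit has a nonzero constant term. Thus the
specialization of $R(0)$ is unbounded as $\varepsilon\to0$, and
$R(0)\notin\Q$.

Assume (II). The term with $b=1$ vanishes, and all the other poles are
simple. Computing the residues, we find
\begin{equation}\label{e:simple}
R(s)=s\sum_{i=1}^g\frac{\tau(\sigma b_i)}{\tau(b_i)}
\prod_{k\ne i}\frac1{x_k-x_i}.
\end{equation}
Here $b_1,\dots,b_g$ are independent variables. Suppose that
$\sigma b_i=b_k^{\pm1}$ for some $k\ne i$. Then the $i$-th term, and no
other, has a pole along the divisor $b_k=1$. If there is no such $i$, then
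each ratio $\tau(\sigma b_i)/\tau(b_i)$ is a sign. By (II), there are $i$
and $k$ for which these signs differ, and then the sum has a pole along
$b_i=b_k$. In both cases the sum is not constant.

It follows that there is $p_1$ such that $R(p)\notin\Q$ for all $p>p_1$.

\subsubsection*{Step 3: specializing to roots of unity.}
Write $R(s)=A(s)/D$, where $A\in\Q[X][s]$ and $D$ is a product of elements
$1-\xi$ with $\xi\in\Xi_0$. Let $T\subset X$ be a finite set containing the
supports of $D$ and of all coefficients of $A$. Let $m$ be the product of
the primes not exceeding $|T|$. Define
$$
\Xi=\Xi_0\cup\{(\xi/\xi')^m:\ \xi,\xi'\in T,\ \xi\ne\xi'\}.
$$
This set does not contain $1$, because $X$ is torsion-free.

Let $p>p_1$, and suppose that $S\in\Q$. By Step 2, $A(p)+2SD$ is a nonzero
element of $\Q[X]$ supported in $T$. By \eqref{e:residue}, its image under
$a$ is zero. This is a linear relation with rational coefficients among at
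most $|T|$ roots of unity. Mann's theorem \cite{Ma} says that in such a
relation, if no proper subsum vanishes, the ratio of any two of the roots is
an $m$-th root of unity. Applying it to a minimal vanishing subsum, we find
$\xi\ne\xi'$ in $T$ with $a(\xi/\xi')^m=1$. This contradicts the assumption
that $a\ne1$ on $\Xi$. \qed

\medskip
The exclusion in Theorem~\ref{t:closed}(2) cannot be removed by this method.
If $\sigma$ is the identity or the inversion, then the sum in
\eqref{e:simple} is, up to sign, a divided difference of a constant. So it
vanishes, and $\beta_0(\ph)=0$ is rational.

\subsection{Examples}

\begin{example}
Let $N$ be a torus with one disk, and let $\ph$ be the monodromy of the
figure-eight knot, so that $\Delta_\ph=t^2-3t+1$. The reciprocal products of
cyclotomic polynomials of degree $2$ are the polynomials $t^2-lt+1$ with
$|l|\le2$. None of them is congruent to $\Delta_\ph$ modulo a prime
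$p\ge7$. So for every such $p$, the class $\ph$ has infinite order for some
spin.
\end{example}

\begin{example}
Let $g=2$ and $\Delta_\ph=t^4-t^3-t^2-t+1$. In the variable $x=t+t^{-1}$
this polynomial is $x^2-x-3$. A monic integer quadratic with both roots in
$[-2,2]$ has linear coefficient at most $4$ in absolute value. If that
coefficient is $-1$, then the constant term is $0$, $-1$ or $-2$. So none of
these quadratics is congruent to $x^2-x-3$ modulo a prime $p\ge7$. If $N$
has a disk, Theorem~\ref{t:boundary} shows that for every $p\ge7$, the class
$\ph$ has infinite order for some spin.

For $p=5$, formula \eqref{e:character} reads $\beta_0=1+x_1x_2$. The
eigenvalues of $\ph^2$ modulo $5$ lift to $\omega^{\pm1}$ and
$\omega^{\pm5}$, where $\omega$ is a primitive $13$-th root of unity. Hence
$$
\beta_0(\ph^2)=1+\omega^4+\omega^{-4}+\omega^6+\omega^{-6}\notin\Q.
$$
So $\rho_{5,0}(\ph)$ has infinite order as well, whether or not $N$ has a
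disk.
\end{example}

\end{document}
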